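\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{|#1|}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Unconditional well-posedness of the skeleton equation]{Unconditional well-posedness of the skeleton equation for arbitrary nonlinear diffusion}
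\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The large deviations of the zero range process are governed by the skeleton equation $\partial_t\rho=\Delta\Phi(\rho)-\nabla\cdot(\Phi^{1/2}(\rho)g)$ with $g\in L^2$. Fehrman and Gess proved its well-posedness among solutions with finite entropy dissipation, under smoothness, growth and convexity conditions on $\Phi$. We prove existence, uniqueness, $L^1$-contraction and weak-strong continuity on the torus among all nonnegative distributional solutions, for all nonnegative integrable data and every increasing homeomorphism $\Phi$ of $[0,\infty)$. No other continuous nondecreasing $\Phi$ with $\Phi(0)=0$ has these properties.

Finite entropy dissipation follows from the equation whenever the initial entropy is finite. Hence the energy condition in the rate function is redundant, and the variational rate function without it is the lower semicontinuous envelope of its restriction to smooth fluctuations. The proofs replace commutator estimates and the doubling of variables by an obstacle problem.
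\end{abstract}

\maketitle

\section{Introduction}

The cost of a density fluctuation $\rho$ of the zero range process with mean jump rate $\Phi$ is given, in the work of Benois, Kipnis, and Landim \cite{BKL,KL}, by the functional
\begin{equation}\label{I0}
I^0(\rho)=\sup_{\psi\in C^\infty_c(Q)}\int_Q\Big(-\rho\,\partial_t\psi-\Phi(\rho)\Delta\psi-\frac12\Phi(\rho)\abs{\nabla\psi}^2\Big),\qquad Q=\TT^d\times(0,T).
\end{equation}
It is finite exactly when $\rho$ solves the skeleton equation
\begin{equation}\label{skel}
\partial_t\rho=\Delta\Phi(\rho)-\nabla\cdot(\Phi^{\frac12}(\rho)g)
\end{equation}
in the sense of distributions, for some control $g\in L^2(Q;\R^d)$. This paper shows that \eqref{skel} is well-posed in this class of solutions, and determines the nonlinearities for which this is so.

The equation is critical for data in $L^1$ and supercritical in $L^r$ for $r>1$ \cite[Section~2.1]{FG}. Its basic formal identity is the entropy balance
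\begin{equation}\label{balance}
\int_{\TT^d}\Psi(\rho(t))+4\int_0^t\!\int_{\TT^d}\abs{\nabla\Phi^{\frac12}(\rho)}^2=\int_{\TT^d}\Psi(\rho_0)+2\int_0^t\!\int_{\TT^d}g\cdot\nabla\Phi^{\frac12}(\rho),
\end{equation}
where $\Psi(\xi)=\int_1^\xi\log(\Phi(s)/\Phi(1))\dd s\in[0,\infty]$. Let $\Ent_\Phi(\TT^d)$ be the set of nonnegative $\rho_0\in L^1(\TT^d)$ with $\int\Psi(\rho_0)<\infty$. For such data, Fehrman and Gess \cite{FG} proved existence, uniqueness and stability within the class of solutions that satisfy the \emph{energy condition}
\begin{equation}\label{energy}
\Phi^{\frac12}(\rho)\in L^2([0,T];H^1(\TT^d)).
\end{equation}
They assume, among other things, that $\Phi'$ is positive and locally $\frac12$-H\"older continuous, that $\Phi$ has polynomial growth, and that $\Phi^{1/2}$ is convex or concave. Among the powers $\Phi(\xi)=\xi^m$ this allows $m\geq1$.

Condition \eqref{energy} is part of their definition of a solution, and both their commutator estimates and their uniqueness proof start from it. Since $I^0$ is not convex in general, it cannot be derived from $I^0(\rho)<\infty$ by convolution alone. Their theorem therefore leaves open whether \eqref{skel} has further solutions, with infinite dissipation. Our first result excludes this. It also removes the entropy condition on the data and the regularity, growth and convexity conditions on $\Phi$. A \emph{distributional solution} is a nonnegative $\rho$ with $\rho,\Phi(\rho)\in L^1(Q)$ that satisfies the equation and the initial condition against smooth test functions (Definition~\ref{def_dist} below).

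\begin{thm*}[Theorems \ref{thm_unique} and \ref{thm_equiv}, Propositions \ref{prop_balance}, \ref{weak_strong}, \ref{prop_exist} and \ref{prop_cont} below]
Let $\Phi$ be an increasing homeomorphism of $[0,\infty)$.
\begin{enumerate}[(1)]
\item For every nonnegative $\rho_0\in L^1(\TT^d)$ and every $g\in L^2(Q;\R^d)$, equation \eqref{skel} has exactly one distributional solution, and it belongs to $C([0,T];L^1(\TT^d))$. Two solutions with the same control satisfy
\[\sup_{t\in[0,T]}\norm{(\rho^1(t)-\rho^2(t))_+}_{L^1(\TT^d)}\leq\norm{(\rho^1_0-\rho^2_0)_+}_{L^1(\TT^d)}.\]
\item If $\rho_{0,n}\rightharpoonup\rho_0$ weakly in $L^1(\TT^d)$ and $g_n\rightharpoonup g$ weakly in $L^2(Q;\R^d)$, then the solutions satisfy $\rho_n\to\rho$ and $\Phi(\rho_n)\to\Phi(\rho)$ strongly in $L^1(Q)$.
\item If $\rho_0\in\Ent_\Phi(\TT^d)$, then \eqref{energy} holds, and \eqref{balance} holds for every $t\in[0,T]$.
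\end{enumerate}
\end{thm*}

This covers $\xi^m$ for every $m>0$ in every dimension, $\log(1+\xi)$, $e^\xi-1$, and singular functions with $\Phi'=0$ almost everywhere. The uniqueness proof is local. It also applies to bounded $\Phi$, and on $\R^d$ (Corollary~\ref{cor_Rd} below). Our second result says that the hypothesis on $\Phi$ cannot be weakened.

\begin{thm*}[Theorem \ref{thm_sharp} below]
Let $\Phi$ be continuous and nondecreasing with $\Phi(0)=0$. Then statements \emph{(1)} and \emph{(2)} both hold if and only if $\Phi$ is strictly increasing and unbounded. If $\Phi$ is strictly increasing and bounded, there is a solution with bounded initial datum that converges, as $t\to T$, to a measure with a nonzero singular part.
\end{thm*}

We next turn to the rate function. The large deviations lower bound is first obtained for the class $\mcS$ of positive bounded fluctuations driven by a smooth potential, and so involves the lower semicontinuous (l.s.c.) envelope of $I^0|_{\mcS}$. In \cite{FG} this envelope is identified, for $\Phi\in C^3((0,\infty))$ as above, with the functional $I$ that equals $I^0$ under \eqref{energy} and is infinite otherwise. The upper bound must then be raised from $I^0$ to $I$ by a separate estimate on the particle system, see \cite[Section~4]{FGH}. We show that there is no gap between the two functionals.

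\begin{thm*}[Theorem \ref{thm_envelope} below]
Let $\Phi$ be an increasing homeomorphism of $[0,\infty)$. On the nonnegative functions in $L^1(Q)$, the functional $I^0$ is the l.s.c.\ envelope of its restriction to $\mcS$. Moreover $I^0(\rho)=I(\rho)$ whenever $\rho\in C([0,T];L^1(\TT^d))$ and $\rho(0)\in\Ent_\Phi(\TT^d)$.
\end{thm*}

The main idea is to regularize the entropy. We write a truncated entropy as a supremum of affine functions of $\rho$, indexed by functions $w$ between two obstacles, and subtract $\frac\ve2\int\abs{\nabla w}^2$ inside the supremum. The maximizer $w$ approximates a truncation of $\Phi(\rho)$. Its time derivative never appears, because it is a maximizer. By the Euler--Lagrange equation, $-\Delta w$ either vanishes or has the sign of $\rho-\Phi^{-1}(w)$. Hence
\begin{equation}\label{sign}
(\Phi(\rho)-w)\,\Delta w\leq0\quad\text{pointwise.}
\end{equation}
The term that would otherwise be a commutator thus has a sign, by monotonicity alone. The same device, applied to $\int(\rho^1-\rho^2)_+$, gives the contraction.

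We do not treat measure-valued data or solutions, or the stochastic PDE studied in \cite{FG}.

\subsection{Comments on the literature}\ 

\emph{The skeleton equation} was first analyzed in \cite{FG}, whose plan we follow: uniqueness is proved for a renormalized class, which is then shown to contain all solutions. The closest later work is that of Fehrman, Gess, and Heydecker \cite{FGH}. They treat the whole space, and replace convexity or concavity by a defective concavity which holds for the uniformly elliptic nonlinearities of the zero range processes they consider. They retain the energy condition. For $\Phi(\xi)=\xi^m$ with $m>1$, Gess and Heydecker \cite{GH1,GH2} derive the rate function from a particle system. The entropy balance for paths of finite dissipation is obtained in \cite{GH1} by time reversal, an idea we reuse in Proposition~\ref{prop_balance}; see also Heinze, Mielke, and Stephan \cite{HMS}.

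\emph{Energy conditions in rate functions} are not needed for the symmetric exclusion process of Kipnis, Olla, and Varadhan \cite{KOV}, whose rate function is convex. In nonconvex problems they are usually built into the definition, as in Quastel, Rezakhanlou, and Varadhan \cite{QRV} and Bertini, Landim, and Mourragui \cite{BLM}.

\emph{Distributional solutions} are well understood in two special cases. For $g=0$ we refer to Br\'ezis and Crandall \cite{BC}, Pierre \cite{P}, and Dahlberg and Kenig \cite{DK}; the last two works also use nonnegativity in place of integrability. For linear diffusion with a drift that is square integrable against the solution, see Bogachev, Krylov, R\"ockner, and Shaposhnikov \cite{BKRS} and Porretta \cite{Po}. For energy solutions of degenerate equations, $L^1$-contraction is classically proved by doubling variables, see Otto \cite{O} and Carrillo \cite{Ca}.

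\emph{The tools used here} have classical origins. Our regularization is a variant of the Moreau--Yosida approximation in $H^{-1}$, the space in which Br\'ezis \cite{B} realized the equation with $g=0$ as a gradient flow. The regularity in Lemma~\ref{lem_obstacle} goes back to Lewy and Stampacchia \cite{LS}. Gaining integrability from the Monge--Amp\`ere equation, as in Lemma~\ref{lem_apriori}, is an idea found in Krylov \cite{K} and Serre \cite{S}. The compactness argument in Proposition~\ref{weak_strong} is of a standard type, see Moussa \cite{M}.

\subsection{Overview}
Section~\ref{sec_skel} defines distributional and entropy solutions and introduces the obstacle problem. Section~\ref{sec_unique} proves that entropy solutions are unique, and Section~\ref{sec_equiv} that every distributional solution is one. Section~\ref{sec_exist} treats stability and existence, Section~\ref{sec_sharp} the necessity of the assumptions, and Section~\ref{sec_envelope} the rate function.

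\section{The skeleton equation}\label{sec_skel}

This section fixes the two notions of solution and proves the variational lemma used in Sections~\ref{sec_unique} and \ref{sec_equiv}. The following assumption is in force unless we say otherwise.

\begin{assumption}\label{as}
The function $\Phi\colon[0,\infty)\to[0,\infty)$ is continuous and strictly increasing, and $\Phi(0)=0$.
\end{assumption}

Let $U$ be an open subset of $\TT^d=\R^d/\mathbb Z^d$ or of $\R^d$, and let $U_T=U\times(0,T)$. On $U_T$ the subscript ``loc'' refers to the space variable only. Throughout,
\[u=\Phi^{\frac12}(\rho),\qquad v=\Phi(\rho),\qquad\Theta_{a,c}(s)=\min(\max(s,a),c).\]

\subsection{Distributional solutions}

\begin{definition}\label{def_dist}
Let $0\leq\rho_0\in L^1_{\rm loc}(U)$ and $g\in L^2_{\rm loc}(U_T;\R^d)$. A nonnegative function $\rho$ is a \emph{distributional solution} of \eqref{skel} if $\rho,v\in L^1_{\rm loc}(U_T)$ and, for every $\zeta\in C^\infty_c(U\times[0,T))$,
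\[\int_U\rho_0\zeta(0)+\int_{U_T}\big(\rho\,\partial_t\zeta+v\Delta\zeta+ug\cdot\nabla\zeta\big)=0.\]
\end{definition}

For $t<0$ we set $\rho=\rho_0$, $u=v=0$ and $g=0$. Then $\partial_t\rho=\Delta v-\nabla\cdot(ug)$ in distributions on $U\times(-\infty,T)$. Let $\kappa^\eta$ be a standard symmetric mollifier in space. We write $f^\eta$ for the convolution of $f$ with the product of $\kappa^\eta$ and a mollifier in time supported in $(0,\eta)$. On compact subsets of $U\times[0,T]$, for small $\eta$, the function $\rho^\eta$ is smooth and
\begin{equation}\label{moll}
\partial_t\rho^\eta=\Delta v^\eta-\nabla\cdot(ug)^\eta,\qquad\rho^\eta(0)=\kappa^\eta*\rho_0,\qquad\abs{(ug)^\eta}^2\leq v^\eta(\abs g^2)^\eta.
\end{equation}

If $U=\TT^d$, then mass is conserved, and $t\mapsto\rho(t)$ has a weakly continuous representative on $[0,T]$ with values in the nonnegative measures. We always use this representative. Whenever $\rho(s)\in L^1(\TT^d)$, the shift $\rho(s+\cdot)$ is a distributional solution with datum $\rho(s)$.

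\subsection{Entropy solutions}
Let $\mcH$ be the set of continuous, nondecreasing, piecewise $C^1$ functions on $[0,\infty)$ that vanish near zero and are constant near infinity. For a bounded function $h$ put
\[S_h(\xi)=\int_0^\xi h(\Phi^{\frac12}(r))\dd r,\qquad L_h(s)=\int_0^s2rh(r)\dd r.\]
Testing \eqref{skel} formally with $\zeta h(u)$ suggests the following definition.

\begin{definition}\label{def_ent}
A distributional solution is an \emph{entropy solution} if $\nabla\Theta_{a,c}(u)\in L^2_{\rm loc}(U_T)$ whenever $0<a<c<\infty$, and if, for all $h\in\mcH$ and $0\leq\zeta\in C^\infty_c(U\times[0,T])$,
\begin{equation}\label{ent}
\int_{U_T}\zeta uh'(u)\big(2\abs{\nabla u}^2-g\cdot\nabla u\big)\leq\int_US_h(\rho_0)\zeta(0)+\int_{U_T}\big(S_h(\rho)\partial_t\zeta+L_h(u)\Delta\zeta+uh(u)g\cdot\nabla\zeta\big).
\end{equation}
\end{definition}

Here $\nabla u$ means $\nabla\Theta_{a,c}(u)$ on $\{a<u<c\}$ and $0$ on $\{u=0\}$. It vanishes almost everywhere on each level set of $u$. If $U=\TT^d$, test functions depending only on time give, for almost every $t$,
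\begin{equation}\label{ent_t}
\int_{\TT^d}S_h(\rho(t))+\int_0^t\!\int_{\TT^d}uh'(u)\big(2\abs{\nabla u}^2-g\cdot\nabla u\big)\leq\int_{\TT^d}S_h(\rho_0).
\end{equation}
We will often use that $2\abs{\nabla u}^2-g\cdot\nabla u\geq-\frac18\abs g^2$.

By a partition of unity, an inequality that is linear in $\zeta\geq0$ need only be checked when the spatial support of $\zeta$ lies in a small ball. We may regard this ball as a subset of $\TT^d$.

\subsection{An obstacle problem}

\begin{lem}\label{lem_obstacle}
Let $\ve>0$, let $\alpha<\beta$, and let $G\in C^1(\TT^d\times[t_0,t_1]\times[\alpha,\beta])$. Define
\[E(t)=\max\Big\{\int_{\TT^d}\Big(G(x,t,w)-\frac\ve2\abs{\nabla w}^2\Big)\colon w\in H^1(\TT^d),\ \alpha\leq w\leq\beta\Big\}.\]
There is a measurable family of maximizers $w(t)$, bounded in $W^{2,p}(\TT^d)$ for every $p<\infty$. The function $E$ is Lipschitz, and almost everywhere
\begin{equation}\label{EL}
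-\ve\Delta w=\partial_wG(x,t,w)\one_{\{\alpha<w<\beta\}},\qquad E'(t)=\int_{\TT^d}\partial_tG(x,t,w).
\end{equation}
\end{lem}

\begin{proof}
Maximizers exist by the direct method. Let $w$ be one and let $\chi$ be smooth. The competitor $\tilde w=\Theta_{\alpha,\beta}(w+s\chi)$ satisfies $\abs{\tilde w-w}\leq\abs{s\chi}$ and $\abs{\nabla\tilde w}\leq\abs{\nabla(w+s\chi)}$. Letting $s\to0$ from both sides gives
\[\ve\Big|\int\nabla w\cdot\nabla\chi\Big|\leq\norm{\partial_wG}_{\infty}\norm\chi_{L^1}.\]
Thus $\Delta w$ is bounded, and $w$ is bounded in every $W^{2,p}$ and in $C^1$. On the open set $\{\alpha<w<\beta\}$ the first identity in \eqref{EL} is the Euler--Lagrange equation. On $\{w=\alpha\}$ and $\{w=\beta\}$ the Hessian of $w$ vanishes almost everywhere.

The function $E$ is a supremum of uniformly Lipschitz functions of $t$. The pairs $(t,w)$ with $w$ maximal at time $t$ form a compact subset of $[t_0,t_1]\times H^1(\TT^d)$, so there is a Borel selection. Finally, the function
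\[s\mapsto E(s)-\int\Big(G(x,s,w(t))-\frac\ve2\abs{\nabla w(t)}^2\Big)\]
is nonnegative and vanishes at $s=t$. This gives the second identity at each interior point where $E$ is differentiable.
\end{proof}

\section{Uniqueness of entropy solutions}\label{sec_unique}

In this section we prove a local Kato inequality for two entropy solutions. The nonlinearity enters only through a sign condition, so we begin with a statement in which $\Phi$ does not appear.

\begin{lem}\label{lem_kato}
Let $\Omega=U\times(-\infty,T)$. Assume that, on compact subsets of $\Omega$, we have $z\in L^1$, $y,q\in L^\infty$ and $g,\nabla y,\nabla q\in L^2$. Assume that, for a signed Radon measure $\mu$ and a constant $K$,
\[\partial_tz=\Delta y-\nabla\cdot(qg)+\mu,\qquad q^2\leq K\abs y,\qquad yz>0\ \text{ a.e.\ on }\{y\neq0\}.\]
Then $\partial_tz_+\leq\Delta y_+-\nabla\cdot(\one_{\{y>0\}}qg)+\abs\mu$ in distributions on $\Omega$.
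\end{lem}

\begin{proof}
\emph{Step 1: Localization.} Let $0\leq\zeta\in C^\infty_c(\Omega)$ have small spatial support, and regard it as compactly supported in $\TT^d\times(t_0,t_1)$. All integrals below are over this cylinder, and we set $g=0$ off the support of $\zeta$. Put $Z=\zeta z$, $Y=\zeta y$, $P=\zeta q$ and $\nu=\zeta\mu$. Then
\[\partial_tZ=\Delta Y-\nabla\cdot(Pg)+f+\nu,\qquad f=z\partial_t\zeta-2\nabla\zeta\cdot\nabla y-y\Delta\zeta+qg\cdot\nabla\zeta.\]
The derivatives of $\zeta$ vanish almost everywhere on $\{\zeta=0\}$. The functions $q$ and $\nabla y$ vanish almost everywhere on $\{y=0\}$, which contains $\{z=0\}$ up to a null set. Hence $f=0$ almost everywhere on $\{Z=0\}$, and an integration by parts gives
\[\int f\one_{\{Z>0\}}=\int\big(z_+\partial_t\zeta+y_+\Delta\zeta+\one_{\{y>0\}}qg\cdot\nabla\zeta\big).\]
Writing $\norm\nu=\int\zeta\dd\abs\mu$, we must therefore show that
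\begin{equation}\label{k_goal}
\int f\one_{\{Z>0\}}+\norm\nu\geq0.
\end{equation}

\emph{Step 2: The regularized positive part.} Apply Lemma~\ref{lem_obstacle} with $G=Z^\eta w$ and $[\alpha,\beta]=[0,1]$. By \eqref{EL} and comparison with the competitor $0$,
\[-\ve\Delta w=Z^\eta\one_{\{0<w<1\}},\qquad\ve\int\abs{\nabla w}^2\leq2\norm Z_{L^1}.\]
For small $\eta$ we have $E(t_0)=E(t_1)=0$, and so
\[0=\int w\,\partial_tZ^\eta=\int\big(Y^\eta\Delta w+(Pg)^\eta\cdot\nabla w+(f^\eta+\nu^\eta)w\big).\]
Since $YZ\geq0$,
\[Y^\eta\Delta w+\abs{Y\Delta w}=(Y^\eta-Y)\Delta w+2(Y\Delta w)_+\leq\ve^{-1}\big(\abs{Y^\eta-Y}\abs{Z^\eta}+2\abs Y\abs{Z^\eta-Z}\big).\]
For fixed $\ve$ the right side tends to zero in $L^1$ as $\eta\to0$, because $Y$ is bounded. Also $(Pg)^\eta\to Pg$ in $L^2$ and $f^\eta\to f$ in $L^1$. We may thus choose $\eta=\eta(\ve)\leq\ve$ so that the maximizer, now called $w_\ve$, satisfies
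\begin{equation}\label{k_diss}
\int\abs{Y\Delta w_\ve}\leq\int g\cdot P\nabla w_\ve+\int fw_\ve+\norm\nu+\ve.
\end{equation}

\emph{Step 3: A weighted gradient bound.} Since $0\leq w_\ve\leq1$ and $P^2\leq C\abs Y$,
\begin{align*}
\int P^2\abs{\nabla w_\ve}^2&=-\int P^2w_\ve\Delta w_\ve-2\int w_\ve P\,\nabla P\cdot\nabla w_\ve\\
&\leq C\int\abs{Y\Delta w_\ve}+\frac12\int P^2\abs{\nabla w_\ve}^2+2\int\abs{\nabla P}^2.
\end{align*}
With \eqref{k_diss} this gives $\norm{P\nabla w_\ve}_{L^2}^2\leq C(1+\norm{P\nabla w_\ve}_{L^2})$. So $P\nabla w_\ve$ is bounded in $L^2$, and along a sequence $\ve\to0$ it has a weak limit $F$.

\emph{Step 4: The limit.} For every smooth $\tilde w$ with values in $[0,1]$, maximality gives
\[\limsup_{\ve\to0}\int(Z_+-Zw_\ve)\leq\int(Z_+-Z\tilde w).\]
The right side can be made arbitrarily small, and $Z_+-Zw_\ve\geq0$. Along a subsequence, therefore, $w_\ve\to\one_{\{Z>0\}}$ almost everywhere on $\{Z\neq0\}$. In particular $\int fw_\ve\to\int f\one_{\{Z>0\}}$, and $w_\ve\to\one_{\{Y>0\}}$ almost everywhere on $\{Y\neq0\}$. Both $YP$ and $\nabla(YP)$ vanish on $\{Y=0\}$. Hence, in distributions,
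\[YP\nabla w_\ve=\nabla(YPw_\ve)-w_\ve\nabla(YP)\to\nabla(Y_+P)-\one_{\{Y>0\}}\nabla(YP)=0.\]
This shows that $YF=0$. On $\{Y=0\}$ we have $P=0$, and so $F=0$ there too. Passing to the limit in \eqref{k_diss} proves \eqref{k_goal}.
\end{proof}

\begin{thm}\label{thm_unique}
Let $\Phi$ satisfy Assumption~\ref{as}, and let $\rho^1,\rho^2$ be entropy solutions on $U$ with the same control $g$. Then, in distributions on $U\times(-\infty,T)$,
\begin{equation}\label{kato}
\partial_t(\rho^1-\rho^2)_+\leq\Delta(v^1-v^2)_+-\nabla\cdot\big((u^1-u^2)_+g\big).
\end{equation}
If $U=\TT^d$, then for almost every $t$,
\begin{equation}\label{contraction}
\int_U(\rho^1(t)-\rho^2(t))_+\leq\int_U(\rho_0^1-\rho_0^2)_+.
\end{equation}
\end{thm}

\begin{proof}
\emph{Step 1: The truncation errors.} For $k>0$ let $h_k(s)=\min((s/k-1)_+,1)$. For $i=1,2$ define the distribution
\[\mu^i_k=\partial_tS_{h_k}(\rho^i)-\Delta L_{h_k}(u^i)+\nabla\cdot(u^ih_k(u^i)g)\quad\text{on }U\times(-\infty,T).\]
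Since $sh_k'(s)\leq2$, inequality \eqref{ent} gives $\mu^i_k\leq f^i_k:=\frac14\abs g^2\one_{\{k<u^i<2k\}}$. So $\mu^i_k$ is a Radon measure, and $\abs{\mu_k^i}\leq2f_k^i-\mu_k^i$.

By dominated convergence, the triple $(S_{h_k}(\rho^i),L_{h_k}(u^i),u^ih_k(u^i)g)$ converges locally in $L^1$ to $0$ as $k\to\infty$, and to $(\rho^i,v^i,u^ig)$ as $k\to0$. In both limits $\mu^i_k\to0$ in distributions, in the second case by the equation. Also $f_k^i\to0$ locally in $L^1$ in both limits. Hence, for every test function $\zeta\geq0$,
\begin{equation}\label{small_mu}
\int\zeta\dd\abs{\mu^i_k}\to0\quad\text{as }k\to0\text{ and as }k\to\infty.
\end{equation}

\emph{Step 2: The comparison.} For $k\geq2$ let $\chi=h_{1/k}-h_k$, which takes values in $[0,1]$ and is positive exactly on $(1/k,2k)$. Let $\sigma(s)=s\chi(s)$ and
\[z=S_\chi(\rho^1)-S_\chi(\rho^2),\qquad y=L_\chi(u^1)-L_\chi(u^2),\qquad q=\sigma(u^1)-\sigma(u^2).\]
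These satisfy the equation in Lemma~\ref{lem_kato} with $\mu=\mu^1_{1/k}-\mu^1_k-\mu^2_{1/k}+\mu^2_k$. The functions $L_\chi$ and $\sigma$ are Lipschitz and locally constant outside $[1/k,2k]$, so $y$ and $q$ have the required regularity.

If $y>0$, then $u^1>u^2$ and the interval $(u^2,u^1)$ meets $\{\chi>0\}$. By continuity of $\Phi$ this gives $z>0$. Likewise $y<0$ implies $z<0$. Finally $\abs{\sigma'}\leq3$, so $\abs{(\sigma^2)'}\leq3L_\chi'$ and
\[q^2\leq\abs{\sigma(u^1)^2-\sigma(u^2)^2}\leq3\abs y.\]
Lemma~\ref{lem_kato} therefore applies. Letting $k\to\infty$, with \eqref{small_mu} and dominated convergence, proves \eqref{kato}. On $\TT^d$, test functions depending only on time give \eqref{contraction}.
\end{proof}

\begin{cor}\label{cor_Rd}
In the setting of Theorem~\ref{thm_unique} let $U=\R^d$ and $g\in L^2(U_T;\R^d)$. Assume that $e^{-\lambda\abs x}(\rho^1-\rho^2)_+\in L^1(U_T)$ for every $\lambda>0$, and that
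\[(v^1-v^2)_+\leq K(\rho^1-\rho^2)_++f\]
for a constant $K\geq0$ and some $f\in L^1(U_T)$. Then \eqref{contraction} holds for almost every $t$.
\end{cor}

\begin{proof}
For $R\geq1$ let $\zeta_R(x)=\exp(1-(1+\abs x^2/R^2)^{1/2})$, so that $\abs{\nabla\zeta_R}+\abs{\Delta\zeta_R}\leq C\zeta_R/R$. We have $(u^1-u^2)_+\abs g\leq(v^1-v^2)_++\abs g^2$. By a cutoff argument we may thus use $\zeta_R$ in \eqref{kato}. The function $X(t)=\int\zeta_R(\rho^1(t)-\rho^2(t))_+$ then satisfies
\[X(t)\leq\int(\rho_0^1-\rho_0^2)_++\frac CR\Big(K\int_0^tX+\norm f_{L^1}+\norm g_{L^2}^2\Big).\]
Apply Gronwall's inequality and let $R\to\infty$.
\end{proof}

The last hypothesis of the corollary holds if $\Phi$ is Lipschitz, as for the zero range processes of \cite{FGH}. Both hypotheses on the solutions hold, for every $\Phi$, if $\rho^1,v^1\in L^1(U_T)$.

\section{Equivalence of entropy solutions and distributional solutions}\label{sec_equiv}

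We now show that the regularity and the inequalities in Definition~\ref{def_ent} are automatic. Consequently Theorem~\ref{thm_unique} and Corollary~\ref{cor_Rd} hold for all distributional solutions. We then deduce the entropy balance.

\begin{thm}\label{thm_equiv}
Let $\Phi$ satisfy Assumption~\ref{as}. Then every distributional solution on $U$ is an entropy solution.
\end{thm}

\begin{proof}
Let $u_\infty=\sup\Phi^{1/2}\in(0,\infty]$. In Steps 1--3 we fix $0<a<c<u_\infty$ and $h=\Theta_{a,c}-a$. We also fix $\zeta$ as in \eqref{ent} with small spatial support, regarded as a function on $\TT^d\times[0,T]$. Being smooth and nonnegative, it satisfies $\abs{\nabla\zeta}^2\leq C\zeta$. Constants do not depend on $\ve$ or $\eta$.

Let $b$ be the inverse of $\Phi^{1/2}$, and for $\xi\geq0$ and $s\in[a,c]$ let
\[\Gamma(\xi,s)=\int_a^s(\xi-b(r))\dd r.\]
The function $\Gamma(\xi,\cdot)$ has the unique maximizer $s=\Theta_{a,c}(\Phi^{1/2}(\xi))$. Its maximum is $\int_a^c(\xi-b(r))_+\dd r$, and differentiation in $\xi$ shows that this equals $S_h(\xi)$.

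\emph{Step 1: The regularized entropy.} Apply Lemma~\ref{lem_obstacle} on $[0,T]$ with $G=\zeta\,\Gamma(\rho^\eta,\sqrt w)$ and $[\alpha,\beta]=[a^2,c^2]$. Write $\phi=\sqrt w$. By \eqref{EL} and \eqref{moll},
\begin{align}
-\ve\Delta w&=\zeta\,\frac{\rho^\eta-b(\phi)}{2\phi}\one_{\{a<\phi<c\}},\label{e_EL}\\
E'&=\int_{\TT^d}\Big(\Gamma(\rho^\eta,\phi)\partial_t\zeta+v^\eta\Delta\big(\zeta(\phi-a)\big)+(ug)^\eta\cdot\nabla\big(\zeta(\phi-a)\big)\Big).\label{e_der}
\end{align}
From $\Delta w=2\phi\Delta\phi+2\abs{\nabla\phi}^2$ we obtain
\[v^\eta\Delta\phi=\frac{(v^\eta-w)\Delta w}{2\phi}+\frac\phi2\Delta w-\frac{v^\eta}\phi\abs{\nabla\phi}^2.\]
Multiply by $\zeta$ and integrate the middle term by parts. With $\omega=(\phi+v^\eta/\phi)^{1/2}$ this gives
\begin{equation}\label{e_id}
\int_{\TT^d}\zeta v^\eta\Delta\phi=\int_{\TT^d}\Big(\zeta\frac{(v^\eta-w)\Delta w}{2\phi}-\zeta\omega^2\abs{\nabla\phi}^2-\phi^2\nabla\zeta\cdot\nabla\phi\Big).
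\end{equation}

The first term on the right is the mollified form of \eqref{sign}. By \eqref{e_EL} its integrand is at most $C\ve^{-1}\zeta R(\rho^\eta,v^\eta)$, where for $\xi,p\geq0$
\[R(\xi,p)=\max_{s\in[a,c]}\big[(p-s^2)(b(s)-\xi)\big]_+.\]
The function $R$ is continuous, and $R(\xi,\Phi(\xi))=0$ by monotonicity. If the product in brackets is positive, then either $\xi<b(s)$ and $p>s^2$, or $\xi>b(s)$ and $p<s^2$. Since $\xi$ and $p$ are nonnegative,
\[R(\xi,p)\leq b(c)p+c^2\xi.\]
This linear bound is the reason that $L^1$-integrability suffices. By Vitali's theorem, $\int_Q\zeta R(\rho^\eta,v^\eta)\to0$ as $\eta\to0$. Choose $\eta=\eta(\ve)\leq\ve$ so that this integral is at most $\ve^2$, and write $\phi_\ve,\omega_\ve$ for the corresponding functions.

Define, on $\{\zeta>0\}$,
\[F_\ve=\sqrt\zeta\,\omega_\ve\nabla\phi_\ve,\qquad A_\ve=\frac{(2v^\eta-\phi_\ve^2)\nabla\zeta+\zeta(ug)^\eta}{\sqrt\zeta\,\omega_\ve},\]
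and set both to zero elsewhere. We have $E(T)\geq0$, by comparison with $w=a^2$, and $E(0)\leq\int\zeta(0)S_h(\rho^\eta(0))$. Integrating \eqref{e_der} in time and using \eqref{e_id} therefore yields
\begin{equation}\label{e_main}
\begin{aligned}
\int_Q\big(\abs{F_\ve}^2-A_\ve\cdot F_\ve\big)\leq{}&\int_{\TT^d}\zeta(0)S_h(\rho^\eta(0))+\int_Q\Gamma(\rho^\eta,\phi_\ve)\partial_t\zeta\\
&+\int_Q(\phi_\ve-a)\big(v^\eta\Delta\zeta+(ug)^\eta\cdot\nabla\zeta\big)+C\ve.
\end{aligned}
\end{equation}

\emph{Step 2: Convergence of the maximizers.} Let $\phi_0=\Theta_{a,c}(u)$. Compare $\phi_\ve^2$ with $\tilde\phi^2$, where $\tilde\phi$ is smooth with values in $[a,c]$. Since $\Gamma$ is Lipschitz in $\xi$,
\[\limsup_{\ve\to0}\int_Q\zeta\big(S_h(\rho)-\Gamma(\rho,\phi_\ve)\big)\leq\int_Q\zeta\big(S_h(\rho)-\Gamma(\rho,\tilde\phi)\big).\]
The right side tends to zero as $\tilde\phi\to\phi_0$ almost everywhere. The integrand on the left is nonnegative, so along a subsequence it tends to zero almost everywhere. As $\phi_0$ is the only maximizer of $\Gamma(\rho,\cdot)$, we get $\phi_\ve\to\phi_0$ almost everywhere on $\{\zeta>0\}$.

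\emph{Step 3: The limit.} Since $\omega_\ve^2\geq(1+v^\eta)/C$, the last inequality in \eqref{moll} gives
\[\abs{A_\ve}^2+\zeta\omega_\ve^2\leq C\big(1+v^\eta+(\abs g^2)^\eta\big)\one_{\{\zeta>0\}}.\]
The right side is uniformly integrable. By Step 2 and Vitali's theorem, $A_\ve\to A_0$ and $\sqrt\zeta\omega_\ve\to\sqrt\zeta\omega_0$ strongly in $L^2(Q)$, where $A_0$ and $\omega_0$ are formed from $\phi_0$, $v$ and $ug$. The right side of \eqref{e_main} converges to the corresponding expression, because the derivatives of $\zeta$ vanish almost everywhere on $\{\zeta=0\}$.

It follows from \eqref{e_main} that $F_\ve$ is bounded in $L^2(Q)$. Since $\omega_\ve^2\geq a$, the gradients $\nabla\phi_\ve$ are bounded in $L^2(\{\zeta>\delta\})$ for each $\delta>0$, and converge weakly there to $\nabla\phi_0$. Taking $\zeta$ independent of time shows that $\nabla\phi_0\in L^2_{\rm loc}(U_T)$. For general $\zeta$ we get $F_\ve\rightharpoonup\sqrt\zeta\omega_0\nabla\phi_0$ weakly in $L^2(Q)$.

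Almost everywhere on $\{\nabla\phi_0\neq0\}$ we have $\phi_0=u$, so that $\omega_0^2=2u$ and $2v-\phi_0^2=\phi_0^2$. Weak lower semicontinuity in \eqref{e_main} now gives
\begin{align*}
\int_Q\zeta u\big(2\abs{\nabla\phi_0}^2-g\cdot\nabla\phi_0\big)\leq{}&\int_{\TT^d}\zeta(0)S_h(\rho_0)+\int_QS_h(\rho)\partial_t\zeta\\
&+\int_Q\big(h(u)(v\Delta\zeta+ug\cdot\nabla\zeta)+\phi_0^2\nabla\phi_0\cdot\nabla\zeta\big).
\end{align*}
Since $L_h(u)=vh(u)-\frac13(\phi_0^3-a^3)$, this is \eqref{ent} for $h=\Theta_{a,c}-a$.

\emph{Step 4: General $h$.} Suppose that $u_\infty<\infty$. The inequality just proved bounds $\int\zeta\abs{\nabla\Theta_{a,c}(u)}^2$ uniformly as $c\uparrow u_\infty$, so the conclusion extends to $c=u_\infty$. Since $u<u_\infty$, it then holds for all $0<a<c<\infty$.

Every piecewise linear $h\in\mcH$ is a combination of the functions $\Theta_{a,c}-a$ with nonnegative coefficients, and \eqref{ent} is linear in $h$. A general $h\in\mcH$ is the uniform limit of piecewise linear interpolants whose derivatives are supported in a fixed compact subset of $(0,\infty)$ and converge boundedly off a countable set. Dominated convergence finishes the proof.
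\end{proof}

In what follows we use that $f\mapsto\int_{\TT^d}\Psi(f)$ is lower semicontinuous on nonnegative integrable functions under convergence in distributions. This follows by mollification from Jensen's inequality and Fatou's lemma.

\begin{prop}\label{prop_balance}
Let $\Phi$ satisfy Assumption~\ref{as}, and let $\rho$ be a distributional solution on $\TT^d$ with $\rho_0\in\Ent_\Phi(\TT^d)$. Then \eqref{energy} holds, and \eqref{balance} holds for every $t$ such that $\rho(t)\in L^1(\TT^d)$.
\end{prop}

\begin{proof}
Let $u_1=\Phi^{1/2}(1)$, $a=u_1/n$ and $c=nu_1$. Take $h=2\log(\Theta_{a,c}/a)$ in \eqref{ent_t}. The function $S_h$ differs by an affine function from
\[\Psi_n(\xi)=\int_1^\xi2\log\big(\Theta_{a,c}(\Phi^{\frac12}(r))/u_1\big)\dd r,\]
and $0\leq\Psi_n\uparrow\Psi$. By conservation of mass, for almost every $t$,
\[\int_{\TT^d}\Psi_n(\rho(t))+\int_0^t\!\int_{\TT^d}\one_{\{a<u<c\}}\big(4\abs{\nabla u}^2-2g\cdot\nabla u\big)\leq\int_{\TT^d}\Psi(\rho_0).\]
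Hence $\nabla\Theta_{a,c}(u)$ is bounded in $L^2(Q)$ uniformly in $n$, which proves \eqref{energy}. Letting $n\to\infty$ gives the inequality ``$\leq$'' in \eqref{balance} for almost every $t$. By lower semicontinuity it holds whenever $\rho(t)\in L^1(\TT^d)$.

Fix such a $t>0$. Then $\rho(t)\in\Ent_\Phi(\TT^d)$. Since $\Delta v=\nabla\cdot(2u\nabla u)$, the reversed path $\rho(t-\cdot)$ is a distributional solution on $(0,t)$ with datum $\rho(t)$ and control $(4\nabla u-g)(t-\cdot)\in L^2$. For this path the inequality just proved reads
\[\int_{\TT^d}\Psi(\rho_0)+4\int_0^t\!\int_{\TT^d}\abs{\nabla u}^2\leq\int_{\TT^d}\Psi(\rho(t))+2\int_0^t\!\int_{\TT^d}(4\nabla u-g)\cdot\nabla u.\]
This is the inequality ``$\geq$'' in \eqref{balance}.
\end{proof}

\section{Existence of distributional solutions}\label{sec_exist}

From now on $U=\TT^d$, and ``solution'' means distributional solution. Section~\ref{sub_prelim} gives estimates that do not require finite entropy. Section~\ref{sub_ws} proves weak-strong continuity, and Section~\ref{sub_ex} uses it to construct solutions.

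\subsection{Preliminaries}\label{sub_prelim}
We use the following facts on optimal transport on the torus, due to Cordero-Erausquin \cite{CE}. Let $f$ be a smooth positive probability density on $\TT^d$. The optimal map from $f$ to Lebesgue measure for the cost $\frac12\operatorname{dist}^2$ is $x-\nabla\varphi(x)$, with $\varphi\in C^2(\TT^d)$ and
\begin{equation}\label{MA}
\abs{\nabla\varphi}\leq\sqrt d,\qquad\mathrm{Id}-D^2\varphi\geq0,\qquad\det(\mathrm{Id}-D^2\varphi)=f.
\end{equation}
Let $W(f)\in[0,d]$ be the optimal cost. By Kantorovich duality, every probability density $\tilde f$ satisfies
\begin{equation}\label{subdiff}
W(\tilde f)\geq W(f)+\int_{\TT^d}\varphi(\tilde f-f).
\end{equation}

\begin{lem}\label{lem_apriori}
Let $\Phi$ satisfy Assumption~\ref{as}, and let $\rho$ be a solution with mass $M$ and control $g$. For $0<a<c$, for $0<A<B$, and for almost every $t$,
\begin{align}
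\int_Q\abs{\nabla\Theta_{a,c}(u)}^2&\leq C(a,c)\big(M+\norm g_{L^2}^2\big),\label{ap1}\\
\int_{\TT^d}(\rho(t)-B)_+&\leq\int_{\TT^d}(\rho_0-A)_++\frac{\norm g_{L^2}^2}{4\log(\Phi(B)/\Phi(A))},\label{ap2}\\
\int_Q\Phi(\rho)\rho^{\frac1d}&\leq M^{\frac1d}\big(4T\Phi(4^dM)+2M+2\norm g_{L^2}^2\big).\label{ap3}
\end{align}
\end{lem}

\begin{proof}
Estimate \eqref{ap1} follows from \eqref{ent_t} with $h=\Theta_{a,c}-a$. For \eqref{ap2} take $a=\Phi^{1/2}(A)$, $c=\Phi^{1/2}(B)$ and $h=\log(\Theta_{a,c}/a)/\log(c/a)$ in \eqref{ent_t}, and note that $(\xi-B)_+\leq S_h(\xi)\leq(\xi-A)_+$ and $sh'(s)\leq1/\log(c/a)$.

For \eqref{ap3} we may assume $M>0$. Let $f(t)=(\rho^\eta(t)+\eta)/(M+\eta)$. By \eqref{subdiff} and the bound on $\nabla\varphi$, the function $t\mapsto W(f(t))$ is Lipschitz, with derivative $\int\varphi\,\partial_tf$ wherever it is differentiable. By \eqref{MA} and the inequality of arithmetic and geometric means, $\Delta\varphi\leq d(1-f^{1/d})$. So \eqref{moll} gives
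\[(M+\eta)\frac{\mathrm d}{\mathrm dt}W(f(t))\leq d\int_{\TT^d}v^\eta(1-f^{\frac1d})+\sqrt d\int_{\TT^d}\abs{(ug)^\eta}.\]
Integrate in time, divide by $d$, and let $\eta\to0$. By Fatou's lemma,
\[X:=\int_Qv(\rho/M)^{\frac1d}\leq M+2\int_Qv+\norm g^2_{L^2}<\infty.\]
Since $v\leq\Phi(4^dM)+\frac14v(\rho/M)^{1/d}$, we have $2\int_Qv\leq2T\Phi(4^dM)+X/2$. This proves \eqref{ap3}.
\end{proof}

\subsection{Weak-strong continuity}\label{sub_ws}
We allow the nonlinearity to vary as well.

\begin{prop}\label{weak_strong}
Let $\Phi_n$ and $\Phi$ satisfy Assumption~\ref{as}, with $\Phi$ unbounded and $\Phi_n\to\Phi$ pointwise. Let $\rho_n$ be solutions for $(\Phi_n,\rho_{0,n},g_n)$, where $\rho_{0,n}\rightharpoonup\rho_0$ in $L^1(\TT^d)$ and $g_n\rightharpoonup g$ in $L^2(Q;\R^d)$. Then there is a solution $\rho$ for $(\Phi,\rho_0,g)$, and
\[\rho_n\to\rho\quad\text{and}\quad\Phi_n(\rho_n)\to\Phi(\rho)\quad\text{strongly in }L^1(Q).\]
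\end{prop}

\begin{proof}
The data are uniformly integrable by the Dunford--Pettis theorem. Letting $n$, $B$ and $A$ tend to infinity in \eqref{ap2}, in this order, shows that the $\rho_n$ are uniformly integrable on $Q$. Along a subsequence $\rho_n\rightharpoonup\rho$ in $L^1(Q)$. The functions $v_n=\Phi_n(\rho_n)$ are also uniformly integrable, by \eqref{ap3} and the bound $v_n\leq\Phi_n(B)+B^{-1/d}v_n\rho_n^{1/d}$.

Fix $0<a<c$, and let $\beta_n=\Theta_{a,c}\circ\Phi_n^{1/2}$, $\beta=\Theta_{a,c}\circ\Phi^{1/2}$ and $w_n=\beta_n(\rho_n)$. Write
\[\int_Q(\rho_n-\rho)w_n=\int_Q\big(\kappa^\eta*(\rho_n-\rho)\big)w_n+\int_Q(\rho_n-\rho)(w_n-\kappa^\eta*w_n).\]
For fixed $\eta$ the equation bounds $\kappa^\eta*\rho_n$ in $W^{1,1}(Q)$, so the first term tends to zero as $n\to\infty$. The function $w_n-\kappa^\eta*w_n$ is bounded by $c$, and by \eqref{ap1} its $L^2$-norm is at most $C\eta$. By uniform integrability, the second term tends to zero with $\eta$, uniformly in $n$. Thus $\int_Q(\rho_n-\rho)w_n\to0$.

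By monotonicity and the unboundedness of $\Phi$, we have $\beta_n\to\beta$ uniformly on $[0,\infty)$. Together with the weak convergence of $\rho_n$ this gives
\[\int_Q(\rho_n-\rho)\big(\beta(\rho_n)-\beta(\rho)\big)\to0.\]
The integrand is nonnegative. Along a diagonal subsequence it tends to zero almost everywhere, simultaneously for all $(a,c)=(1/j,j)$ with integer $j\geq2$. As $\Phi$ is strictly increasing, $\rho_n\to\rho$ almost everywhere.

By Vitali's theorem $\rho_n\to\rho$ and $v_n\to\Phi(\rho)$ in $L^1(Q)$. Hence $v_n^{1/2}\to\Phi^{1/2}(\rho)$ in $L^2(Q)$, and we may pass to the limit in Definition~\ref{def_dist}. The limit is unique by Theorems~\ref{thm_unique} and \ref{thm_equiv}, so the whole sequence converges.
\end{proof}

\subsection{Existence of solutions}\label{sub_ex}
We approximate by fluctuations driven by smooth potentials. The potential is chosen by a Galerkin condition, which ensures that the approximation does not increase the cost.

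\begin{definition}\label{def_S}
Let $\mcS$ be the set of solutions $\rho$ that are bounded and bounded away from zero, have a smooth positive initial datum, and have the control $\Phi^{1/2}(\rho)\nabla H$ for some potential $H\in C^\infty(\TT^d\times[0,T])$.
\end{definition}

\begin{lem}\label{lem_galerkin}
Let $\Phi$ satisfy Assumption~\ref{as} and be unbounded. Let $\rho_0$ be smooth and positive, let $g\in L^2(Q;\R^d)$, and let $\delta>0$. Let $V\subseteq C^\infty(\TT^d\times[0,T])$ be a finite-dimensional space of functions with zero spatial mean. Then there is $\rho\in\mcS$, with datum $\rho_0$ and potential $H\in V$, such that
\begin{equation}\label{galerkin}
\int_Q(v+\delta)\nabla H\cdot\nabla\psi=\int_Qug\cdot\nabla\psi\quad\text{for all }\psi\in V.
\end{equation}
\end{lem}

\begin{proof}
Give $V$ the inner product $\int_Q\nabla H\cdot\nabla\psi$. First suppose that $\Phi$ is smooth on $\R$, with $\Phi'$ between two positive constants. For $H\in V$, the uniformly parabolic equation $\partial_t\rho=\Delta\Phi(\rho)-\nabla\cdot(\Phi(\rho)\nabla H)$ has a classical solution $\rho^H$ on $[0,T]$ with datum $\rho_0$ \cite[Chapter~V]{LSU}. The function $p=e^{-H}v^H$ satisfies
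\[\partial_tp+p\,\partial_tH=\Phi'(\rho^H)(\Delta p+\nabla H\cdot\nabla p).\]
With $\Lambda=2\norm H_\infty+T\norm{\partial_tH}_\infty$, the maximum principle gives
\begin{equation}\label{maxp}
e^{-\Lambda}\Phi(\min\rho_0)\leq v^H\leq e^{\Lambda}\Phi(\max\rho_0).
\end{equation}
For $H,\tilde H$ in a bounded subset of $V$, the differences $z=\rho^H-\rho^{\tilde H}$ and $y=v^H-v^{\tilde H}$ satisfy
\[\frac12\frac{\mathrm d}{\mathrm dt}\norm z_{\dot H^{-1}}^2+\int_{\TT^d}zy\leq C\norm z_{\dot H^{-1}}\big(\norm y_{L^2}+\norm{\nabla(H-\tilde H)}_{L^2}\big).\]
Since $y^2\leq Czy$, Gronwall's inequality shows that $H\mapsto v^H$ is continuous from $V$ to $L^2(Q)$. Hence the map $\mathcal F\colon V\to V$ defined by
\[\langle\mathcal F(H),\psi\rangle=\int_Q\big((v^H+\delta)\nabla H-u^Hg\big)\cdot\nabla\psi\]
is continuous. It satisfies $\langle\mathcal F(H),H\rangle\geq\delta\norm H_V^2-\frac14\norm g_{L^2}^2$. By Brouwer's theorem it has a zero with $\norm H_V^2\leq\norm g_{L^2}^2/(4\delta)$.

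A general $\Phi$ is a pointwise limit of functions $\Phi_n$ of this kind with $\Phi_n(0)=0$. The corresponding potentials $H_n$ are bounded in $V$, so along a subsequence $H_n\to H$. By \eqref{maxp} the functions $\Phi_n(\rho_n)$ take values in a fixed compact subset of $(0,\infty)$. In particular the controls $\Phi_n^{1/2}(\rho_n)\nabla H_n$ are bounded, and Proposition~\ref{weak_strong} applies along a further subsequence. The limit $\rho$ is a solution with control $u\nabla H$ and satisfies \eqref{galerkin}. It is bounded and bounded away from zero because $\Phi$ is a homeomorphism.
\end{proof}

\begin{prop}\label{prop_exist}
Let $\Phi$ satisfy Assumption~\ref{as} and be unbounded. For every nonnegative $\rho_0\in L^1(\TT^d)$ and every $g\in L^2(Q;\R^d)$ there is a solution $\rho$. It is the limit in $L^1(Q)$ of elements $\rho_j\in\mcS$ with data $\kappa^{1/j}*\rho_0+1/j$ and controls $g_j$ satisfying $\norm{g_j}_{L^2}\leq\norm g_{L^2}$.
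\end{prop}

\begin{proof}
Choose increasing spaces $V_j$ as in Lemma~\ref{lem_galerkin} whose union is $C^1$-dense in the smooth functions with zero spatial mean. Apply the lemma with $V_j$, $\delta=1/j$ and the stated data. This gives $\rho_j$ and $H_j$, and we set $g_j=u_j\nabla H_j$. Taking $\psi=H_j$ in \eqref{galerkin},
\[\norm{g_j}_{L^2}^2+\frac1j\norm{\nabla H_j}_{L^2}^2=\int_Qg\cdot g_j.\]
Thus $\norm{g_j}_{L^2}\leq\norm g_{L^2}$ and $\frac1j\norm{\nabla H_j}_{L^2}\leq j^{-1/2}\norm g_{L^2}$. Along a subsequence $g_j\rightharpoonup\bar g$. By Proposition~\ref{weak_strong}, $\rho_j$ converges to a solution $\rho$ with datum $\rho_0$ and control $\bar g$. Passing to the limit in \eqref{galerkin} gives $\int_Qu\bar g\cdot\nabla\psi=\int_Qug\cdot\nabla\psi$ for $\psi\in\bigcup_jV_j$, and hence for all smooth $\psi$. So $\rho$ is also a solution with control $g$. By uniqueness the whole sequence converges.
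\end{proof}

\begin{prop}\label{prop_cont}
Let $\Phi$ satisfy Assumption~\ref{as} and be unbounded. Then every solution belongs to $C([0,T];L^1(\TT^d))$.
\end{prop}

\begin{proof}
By \eqref{ap2} the functions $\rho(t)$ are uniformly integrable for $t$ in a set of full measure. By weak continuity, $\rho(t)\in L^1(\TT^d)$ for every $t$.

Suppose first that $\rho_0\in\Ent_\Phi(\TT^d)$. By Proposition~\ref{prop_balance}, $t\mapsto\int\Psi(\rho(t))$ is finite and continuous. If $t_n\to t$, lower semicontinuity then shows that the nonnegative functions
\[\tfrac12\Psi(\rho(t_n))+\tfrac12\Psi(\rho(t))-\Psi\big(\tfrac12\rho(t_n)+\tfrac12\rho(t)\big)\]
tend to zero in $L^1(\TT^d)$. As $\Psi$ is strictly convex, $\rho(t_n)\to\rho(t)$ in measure, and by conservation of mass also in $L^1(\TT^d)$.

In general, the data $\Theta_{1/n,n}(\rho_0)$ lie in $\Ent_\Phi(\TT^d)$ and converge to $\rho_0$ in $L^1(\TT^d)$. By \eqref{contraction}, the corresponding solutions are Cauchy in $C([0,T];L^1(\TT^d))$ with limit $\rho$.
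\end{proof}

\section{Necessity of the assumptions}\label{sec_sharp}

We show that a flat piece of $\Phi$ destroys weak-strong continuity, and that every bounded $\Phi$ satisfying Assumption~\ref{as} allows condensation at finite cost.

\begin{thm}\label{thm_sharp}
Let $\Phi$ be continuous and nondecreasing with $\Phi(0)=0$.
\begin{enumerate}[(i)]
\item If $\Phi$ is not strictly increasing, there are solutions with $g=0$ whose data converge weakly in $L^1(\TT^d)$ and which do not converge strongly in $L^1(Q)$.
\item If $\Phi$ is strictly increasing and bounded, there are a continuous $\rho_0\geq1$ and a control $g\in L^2(Q;\R^d)$ for which a solution exists, is unique, and satisfies $\rho(t)\rightharpoonup1+\delta_0(x_1)$ as $t\to T$. In particular there is no solution in $C([0,T];L^1(\TT^d))$.
\end{enumerate}
\end{thm}

\begin{proof}
If $\Phi$ is constant on $[\xi_1,\xi_2]$, then the functions $\xi_1+(\xi_2-\xi_1)\sin^2(2\pi nx_1)$ are stationary solutions with $g=0$. This proves (i). For (ii), uniqueness follows from Theorems~\ref{thm_unique} and \ref{thm_equiv}. We construct a solution that depends only on $x=x_1\in[-\frac12,\frac12]$.

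\emph{Step 1: The profiles.} Define a continuous nondecreasing $\beta\colon\R\to[1,\infty)$ as follows. Let $\beta=1$ on $(-\infty,0]$, and for integers $k\geq0$ let $\beta(k)=e^k$, with $\Phi\circ\beta$ affine on $[k,k+1]$. The slopes $\gamma_k=\Phi(e^{k+1})-\Phi(e^k)$ are positive and summable. Let
\[B(s)=\int_{-\infty}^s(\beta(s')-1)e^{-s'/2}\dd s'.\]
Since $e^{s-1}\leq\beta(s)\leq e^{s+1}$ for $s\geq0$, both $B$ and $B'$ lie between $0$ and $Ce^{s/2}$ on $\R$. Fix $\tau_0$ with $B(\tau_0)>2$. For $\tau\geq\tau_0$ we also have $B(\tau)\geq e^{\tau/2}/C$. For such $\tau$ define
\[r=\frac{e^{-\tau/2}}{B(\tau)},\qquad\sigma=\tau-2\log\Big(1+\frac{\abs x}r\Big),\qquad N=\frac{\operatorname{sgn}x}2\Big(1-\frac{B(\sigma)}{B(\tau)}\Big).\]
Then $r$ is comparable to $e^{-\tau}$ and $\abs{r'}\leq Cr$. Hence $\abs{\partial_\tau\sigma}\leq C$. Moreover
\[\partial_x\sigma=-\frac2re^{(\sigma-\tau)/2}\operatorname{sgn}x,\qquad\partial_xN=\beta(\sigma)-1.\]
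For $\abs x\geq1/B(\tau)$ we have $\sigma\leq0$, so $\beta(\sigma)=1$ and $N=\pm\frac12$ there. Thus $\beta(\sigma)-1$ is a probability density on the circle, and it converges to $\delta_0$ as $\tau\to\infty$. The flux $j=-\partial_\tau N$ vanishes near $x=\pm\frac12$ and satisfies $\partial_\tau\beta(\sigma)+\partial_xj=0$.

\emph{Step 2: The estimates.} We have $\abs j\leq Ce^{(\sigma-\tau)/2}=C(1+\abs x/r)^{-1}$, so $\int j^2\dd x\leq Ce^{-\tau}$. Changing variables from $x$ to $\sigma$,
\[\int\abs{\partial_x\Phi(\beta(\sigma))}^2\dd x=\frac4r\int_0^\tau\gamma_{\lfloor s\rfloor}^2e^{(s-\tau)/2}\dd s\leq Ce^\tau D(\tau)^2,\qquad D(\tau)=\sum_{0\leq k\leq\tau}\gamma_ke^{(k-\tau)/4}.\]
Note that $\int_0^\infty D=4\sum_k\gamma_k<\infty$ and that $D(\tau)\geq\gamma_0e^{-\tau/4}$.

\emph{Step 3: The time change.} Let $t=\lambda\int_{\tau_0}^\tau e^{-s}D(s)^{-1}\dd s$. The integral converges as $\tau\to\infty$, and we choose $\lambda$ so that the limiting value of $t$ is $T$. Then $\dot\tau=e^\tau D(\tau)/\lambda$. The function $\rho=\beta(\sigma)$, evaluated at $\tau=\tau(t)$, solves \eqref{skel} with
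\[g=\Phi^{-\frac12}(\rho)\big(\dot\tau j+\partial_x\Phi(\rho)\big)e_1.\]
Since $\Phi(\rho)\geq\Phi(1)>0$, Step 2 gives
\[\norm g_{L^2}^2\leq C\int_0^T\big(\dot\tau^2e^{-\tau}+e^\tau D^2\big)\dd t=C\Big(\frac1\lambda+\lambda\Big)\int_{\tau_0}^\infty D\dd\tau<\infty.\qedhere\]
\end{proof}

\section{The lower semicontinuous envelope without the energy condition}\label{sec_envelope}

In this section we apply the preceding results to the rate function. For nonnegative $\rho\in L^1(Q)$, define $I^0(\rho)$ by \eqref{I0} if $\Phi(\rho)\in L^1(Q)$, and let $I^0(\rho)=\infty$ otherwise. If $\Phi(\rho)\in L^1(Q)$, then as in \cite[Section~8]{FG},
\begin{equation}\label{riesz}
I^0(\rho)=\frac12\min\big\{\norm g_{L^2}^2\colon\eqref{skel}\text{ holds in distributions on }Q\big\},
\end{equation}
with $\min\emptyset=\infty$. Indeed, ``$\leq$'' is Young's inequality. Conversely, if $I^0(\rho)<\infty$, scaling $\psi$ shows that the linear part of \eqref{I0} is bounded by $(2I^0(\rho))^{1/2}\norm{u\nabla\psi}_{L^2}$, and the Riesz representation theorem provides $g$.

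For $\rho\in C([0,T];L^1(\TT^d))$ with $\rho(0)\in\Ent_\Phi(\TT^d)$, the rate function $I(\rho)$ of \cite{FG} is given by the right side of \eqref{riesz} if \eqref{energy} holds, and is infinite otherwise.

\begin{thm}\label{thm_envelope}
Let $\Phi$ satisfy Assumption~\ref{as}, and let $\rho\in L^1(Q)$ be nonnegative.
\begin{enumerate}[(i)]
\item If $\rho\in C([0,T];L^1(\TT^d))$ and $\rho(0)\in\Ent_\Phi(\TT^d)$, then $I^0(\rho)=I(\rho)$.
\item If $\Phi$ is unbounded, then
\[I^0(\rho)=\inf\Big\{\liminf_{n\to\infty}I^0(\rho_n)\colon\rho_n\in\mcS,\ \rho_n\to\rho\text{ in }L^1(Q)\Big\}.\]
\end{enumerate}
\end{thm}

\begin{proof}
In (i), if $I^0(\rho)<\infty$ then $\rho$ is a solution with datum $\rho(0)$, by \eqref{riesz}. Proposition~\ref{prop_balance} gives \eqref{energy}, and so $I(\rho)=I^0(\rho)$. If $I^0(\rho)=\infty$, then $I(\rho)=\infty$ as well. We prove (ii) in two steps.

\emph{Step 1: Lower semicontinuity.} Let $\rho_n\to\rho$ in $L^1(Q)$ with $I^0(\rho_n)$ bounded. Each $\rho_n$ has constant mass, and these masses are bounded. For almost every $s$, the shift $\rho_n(s+\cdot)$ is a solution on $(0,T-s)$ with datum $\rho_n(s)\in L^1(\TT^d)$. Estimate \eqref{ap3} depends on the datum only through its mass, so letting $s\to0$ bounds $\int_Q\Phi(\rho_n)\rho_n^{1/d}$ uniformly in $n$. Hence the $\Phi(\rho_n)$ are uniformly integrable, and $\Phi(\rho_n)\to\Phi(\rho)$ in $L^1(Q)$. Each integral in \eqref{I0} therefore converges, which gives $I^0(\rho)\leq\liminf I^0(\rho_n)$.

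\emph{Step 2: The approximation.} Let $I^0(\rho)<\infty$ and let $g$ attain the minimum in \eqref{riesz}. For almost every $s$, let $\rho^s$ be the solution on $(0,T)$ with datum $\rho(s)$ and control $g(s+\cdot)\one_{(0,T-s)}$. By uniqueness, $\rho^s=\rho(s+\cdot)$ on $(0,T-s)$. By conservation of mass and the continuity of translations, $\rho^s\to\rho$ in $L^1(Q)$ as $s\to0$. By Proposition~\ref{prop_exist} and \eqref{riesz}, each $\rho^s$ is a limit of elements of $\mcS$ on which $I^0\leq\frac12\norm g_{L^2}^2=I^0(\rho)$. A diagonal sequence completes the proof.
\end{proof}

\begin{remark}
By Step 1, enlarging $\mcS$ does not change the envelope. In particular (ii) holds for the class used in \cite{FG}, which allows $H\in C^{3,1}$. The envelope is also finite on some paths of infinite initial entropy. For example, it vanishes on the heat kernel when $\Phi(\xi)=\xi$. This is why we compare it with $I$ only on the paths in (i).
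\end{remark}

\begin{thebibliography}{99}

\bibitem{BKL} O. Benois, C. Kipnis, and C. Landim. Large deviations from the hydrodynamical limit of mean zero asymmetric zero range processes. \emph{Stochastic Process. Appl.} 55 (1995), 65--89.

\bibitem{BLM} L. Bertini, C. Landim, and M. Mourragui. Dynamical large deviations for the boundary driven weakly asymmetric exclusion process. \emph{Ann. Probab.} 37 (2009), 2357--2403.

\bibitem{BKRS} V. I. Bogachev, N. V. Krylov, M. R\"ockner, and S. V. Shaposhnikov. \emph{Fokker--Planck--Kolmogorov equations}. American Mathematical Society, 2015.

\bibitem{B} H. Br\'ezis. Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations. In \emph{Contributions to nonlinear functional analysis}, Academic Press, 1971, 101--156.

\bibitem{BC} H. Br\'ezis and M. G. Crandall. Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$. \emph{J. Math. Pures Appl.} 58 (1979), 153--163.

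\bibitem{Ca} J. Carrillo. Entropy solutions for nonlinear degenerate problems. \emph{Arch. Ration. Mech. Anal.} 147 (1999), 269--361.

\bibitem{CE} D. Cordero-Erausquin. Sur le transport de mesures p\'eriodiques. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 329 (1999), 199--202.

\bibitem{DK} B. E. J. Dahlberg and C. E. Kenig. Weak solutions of the porous medium equation. \emph{Trans. Amer. Math. Soc.} 336 (1993), 711--725.

\bibitem{FG} B. Fehrman and B. Gess. Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift. \emph{Invent. Math.} 234 (2023), 573--636.

\bibitem{FGH} B. Fehrman, B. Gess, and D. Heydecker. Matching large deviation bounds of the zero-range process in the whole space. arXiv:2507.23452.

\bibitem{GH1} B. Gess and D. Heydecker. The porous medium equation: large deviations and gradient flow with degenerate and unbounded diffusion. arXiv:2303.11289.

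\bibitem{GH2} B. Gess and D. Heydecker. The porous medium equation: multiscale integrability in large deviations. arXiv:2602.09547.

\bibitem{HMS} G. Heinze, A. Mielke, and A. Stephan. From chemical reactions to the porous medium equation: a discrete-to-continuum limit via convergence of gradient systems. arXiv:2612.07533.

\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling limits of interacting particle systems}. Springer, 1999.

\bibitem{KOV} C. Kipnis, S. Olla, and S. R. S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. \emph{Comm. Pure Appl. Math.} 42 (1989), 115--137.

\bibitem{K} N. V. Krylov. \emph{Controlled diffusion processes}. Springer, 1980.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, and N. N. Ural'ceva. \emph{Linear and quasi-linear equations of parabolic type}. American Mathematical Society, 1968.

\bibitem{LS} H. Lewy and G. Stampacchia. On the regularity of the solution of a variational inequality. \emph{Comm. Pure Appl. Math.} 22 (1969), 153--188.

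\bibitem{M} A. Moussa. Some variants of the classical Aubin--Lions lemma. \emph{J. Evol. Equ.} 16 (2016), 65--93.

\bibitem{O} F. Otto. $L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations. \emph{J. Differential Equations} 131 (1996), 20--38.

\bibitem{P} M. Pierre. Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure. \emph{Nonlinear Anal.} 6 (1982), 175--187.

\bibitem{Po} A. Porretta. Weak solutions to Fokker--Planck equations and mean field games. \emph{Arch. Ration. Mech. Anal.} 216 (2015), 1--62.

\bibitem{QRV} J. Quastel, F. Rezakhanlou, and S. R. S. Varadhan. Large deviations for the symmetric simple exclusion process in dimensions $d\geq3$. \emph{Probab. Theory Related Fields} 113 (1999), 1--84.

\bibitem{S} D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.

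\end{thebibliography}

\end{document}
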